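\documentclass{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\bp}{(b_0\cdot\partial)}
\newcommand{\tv}{\widetilde v}
\newcommand{\tw}{\widetilde w}
\numberwithin{equation}{section}

\begin{document}
\title{Finite-Time Breakdown for the Incompressible Free-Boundary Magnetohydrodynamics Equations with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
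\maketitle

\begin{abstract}
We prove finite-time breakdown for the three-dimensional free-boundary ideal magnetohydrodynamics equations with surface tension, for smooth data with connected boundary. The breakdown persists if the fluid is allowed to pass through itself. The data are axisymmetric, with a swirl-free velocity and an azimuthal, possibly zero, magnetic field. If the fluid is a solid torus, then \emph{every} solution breaks down, before an explicit time that depends only on conserved quantities. If the fluid is simply connected, then carving an arbitrarily small pore with a neck of radius $\delta$ gives a simply connected drop of life span $O(\delta^{3/2}|\log\delta|^{1/2})$, even if it starts from rest. In both cases no classical solution, and no symmetric weak solution with a Lipschitz flow map, reaches the stated time. The results include the capillary Euler equations. The proof uses a virial identity with a sign, which in the simply connected case is applied on the upper sheets of a covering space.
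\end{abstract}
\tableofcontents

\section{Introduction}
This paper concerns the life span of a drop of inviscid, perfectly conducting liquid that is surrounded by vacuum and subject to surface tension. In the bounded region $\Omega(t)\subset\R^3$ filled by the liquid, the velocity $u$, the magnetic field $B$ and the total pressure $P=p+\frac12|B|^2$ obey the incompressible ideal magnetohydrodynamics (MHD) equations
\begin{equation}\label{MHD}
\begin{cases}
\p_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla P=0,\\
\p_tB+u\cdot\nabla B-B\cdot\nabla u=0,\\
\dive u=\dive B=0.
\end{cases}
\end{equation}
The boundary is carried by $u$, and
\begin{equation}\label{BC}
P=\sigma\HH,\qquad B\cdot n=0\qquad\text{on }\p\Omega(t).
\end{equation}
Here $n$ is the outward unit normal, $\HH$ is the sum of the principal curvatures (positive on a sphere), and $\sigma>0$ is fixed. The choice $B=0$ gives the capillary Euler equations. Smooth solutions conserve the volume $V=|\Omega(t)|$ and the energy
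\begin{equation}\label{energy}
E=\frac12\int_{\Omega(t)}\big(|u|^2+|B|^2\big)\,dx+\sigma|\p\Omega(t)|.
\end{equation}

For short times surface tension is a stabilizing force. C.~Luo and Zhang \cite{LZ} used it to bound Sobolev norms of the Lagrangian flow map without any sign condition on the pressure. We ask whether the flow map can stay regular for all time. We show that for large classes of smooth data it cannot, and that surface tension is itself a cause of the failure.

\subsection{History and background}
\noindent\textbf{Earlier work}

The short-time theory is well developed. For the capillary Euler equations see \cite{CS07,SZ}, and for MHD without surface tension see \cite{HL,GW,IPTT}. For \eqref{MHD}--\eqref{BC}, the estimates of \cite{LZ} were followed by local well-posedness in a slab \cite{GLZ} and in simply connected domains \cite{LX}. Hao and Yang \cite{HY} and T.~Luo and Yang \cite{LY1} proved continuation criteria in general domains. Such criteria list the ways in which a solution may end, but do not say whether a given solution does.

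Three kinds of breakdown from smooth data are relevant here. The first is the \emph{splash}, in which two parts of the boundary collide. It was found for water waves by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG1,CCFGG2}, for three-dimensional Euler flows by Coutand and Shkoller \cite{CS14}, and for \eqref{MHD}--\eqref{BC} in \cite{LY1}. In a splash the flow map stays regular and only ceases to be injective, so Lagrangian norms such as those of \cite{LZ} do not detect it. Coutand \cite{Cou} showed for a class of symmetric planar interfaces that either contact or blow-up occurs in finite time.

The second is the \emph{collapse of an enclosed cavity}, which goes back to Rayleigh's spherical solution \cite{Ray}. T.~Luo and Yang \cite{LY2} recently constructed capillary potential flows in which a tubular cavity shrinks to a circle, and found their sharp asymptotics; see \cite{LY3} for flows with vorticity. The flows of \cite{LY2} are particular solutions with a prescribed terminal state. Their boundary has two components, one of which disappears.

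The third is \emph{blow-up in the bulk}, recently obtained for the Euler equations without a free boundary \cite{OAI,Zh}. It is driven by vorticity, and it does not occur for smooth axisymmetric Euler flows without swirl in $\R^3$ \cite{UY}.
\bigskip

\noindent\textbf{New results}

We consider axisymmetric data with connected boundary, no swirl and an azimuthal magnetic field. The fluid is then either a ring or a simply connected drop.

For rings we prove that there is no global solution at all, whatever the shape, the velocity and the strength of the field. The collapse of liquid rings has been observed and modelled in \cite{DPQC}; we do not know of an earlier proof. For simply connected drops global solutions exist, the round ball at rest being one. Here we prove that data with arbitrarily short life span are dense in the sense of the energy.

Both statements hold for the Lagrangian system with no injectivity requirement, so a splash does not account for them. To our knowledge they are the first obstructions of this kind for capillary Euler or MHD flows with a connected boundary. They also apply to irrotational flows, so the mechanism belongs to the free boundary.

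\subsection{MHD system in Lagrangian coordinates and the main results}
Let $\Omega=\Omega(0)$ and $\Gamma=\p\Omega$, and let $v_0,b_0$ be the initial velocity and magnetic field. Let $\eta(t,y)$ be the flow map, and put $v=\p_t\eta$ and $Q=P\circ\eta$. We write $\p$ for derivatives in $y$ and $\nabla=(\p\eta)^{-T}\p$ for Eulerian derivatives, with $(\nabla w)_{ij}=\nabla_jw_i$. The magnetic field is frozen in, $b:=B\circ\eta=\bp\eta$ (see \cite{GW,LZ}). Hence \eqref{MHD}--\eqref{BC} becomes
\begin{equation}\label{MHDL}
\begin{cases}
\p_tv-\bp^2\eta+\nabla Q=0,\quad \det\p\eta=1&\text{in }[0,T]\times\overline\Omega,\\
Q=\sigma\HH&\text{on }[0,T]\times\Gamma,\\
\eta(0,y)=y,\quad v(0,y)=v_0(y).
\end{cases}
\end{equation}
From now on $\HH$, $n$ and $dS$ refer to the parametrized surface $\eta(t,\cdot)|_\Gamma$, and $A(t)=\int_\Gamma dS$ is its area. A \emph{classical solution} is a pair $\eta,Q\in C^4([0,T]\times\overline\Omega)$ solving \eqref{MHDL}. We do not require $\eta(t,\cdot)$ to be injective or symmetric.

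Let $(r,\theta,z)$ be cylindrical coordinates with frame $e_r,e_\theta,e_z$, and write $w^r=w\cdot e_r$.

\begin{defn}
The data $(\Omega,v_0,b_0)$ are \emph{admissible} if the following hold.
\begin{itemize}
\item $\Omega$ is a smooth bounded domain with connected boundary, invariant under rotations about the $z$-axis.
\item $v_0\in C^\infty(\overline\Omega)$ is axisymmetric, $\dive v_0=0$ and $v_0\cdot e_\theta=0$.
\item $b_0=\beta\,re_\theta$, where $\beta\in C^\infty(\overline\Omega)$ does not depend on $\theta$.
\end{itemize}
\end{defn}
Such a field $b_0$ is divergence free and tangent to every surface of revolution. The generating curve of $\Gamma$ is either a closed curve in $\{r>0\}$, and then we call $\Omega$ a \emph{ring}, or an arc with both ends on the axis, and then $\Omega$ is diffeomorphic to a ball.

Our results also exclude much rougher solutions. Let $\eta$ be Lipschitz with $\det\p\eta=1$. We call $W:[0,T]\times\overline\Omega\to\R^3$ a \emph{local field} if near each point it has the form $\xi\circ\eta$, where $\xi$ is a smooth time-independent vector field defined near the image of that point. Then $\nabla W=(\nabla\xi)\circ\eta$ is well defined and continuous, and we set $\dive W=\operatorname{tr}\nabla W$. These are the natural test fields for a fluid that may overlap itself.

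\begin{defn}\label{weakdef}
For admissible data with energy $E$, a \emph{Lipschitz solution} on $[0,T]$ is a Lipschitz map $\eta:[0,T]\times\overline\Omega\to\R^3$ with the following properties, where $v=\p_t\eta$ and $b=\bp\eta$.
\begin{enumerate}
\item[(i)] $\eta(0,y)=y$, and $\det\p\eta(t,\cdot)=1$ almost everywhere for each $t$.
\item[(ii)] $\eta(t,y)=R(t,r,z)e_r+Z(t,r,z)e_z$, where $(r,\theta,z)$ are the coordinates of $y$.
\item[(iii)] $\frac12\int_\Omega(|v|^2+|b|^2)\,dy+\sigma A(t)\le E$ for almost every $t$.
\item[(iv)] Let $T'\le T$ and let $W$ be a divergence-free local field on $[0,T']\times\overline\Omega$. Then $\int_\Omega v\cdot W\,dy$ agrees for almost every $t\le T'$ with a Lipschitz function, which equals $\int_\Omega v_0\cdot W(0)\,dy$ at $t=0$ and satisfies
\begin{equation}\label{mom}
\frac{d}{dt}\int_\Omega v\cdot W\,dy=\int_\Omega\nabla W:(v\otimes v-b\otimes b)\,dy+\sigma\int_\Gamma\nabla W:(n\otimes n)\,dS.
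\end{equation}
\end{enumerate}
\end{defn}
We show in Section~\ref{secsym} that every classical solution with admissible data is a Lipschitz solution.

\begin{thm}[Every ring breaks down]\label{ringthm}
Let $(\Omega,v_0,b_0)$ be admissible, with volume $V$ and energy $E$, and let $\Omega$ be a ring. Define $\omega>0$ and $\mu_0$ by
\begin{equation}\label{omega}
\omega^2=\frac1V\int_\Omega\frac{|b_0|^2}{r^2}\,dy+\frac{64\pi^2\sigma^4V}{E^3},\qquad\mu_0=\frac1V\int_\Omega\frac{v_0^r}{r}\,dy.
\end{equation}
If there is a classical solution or a Lipschitz solution on $[0,T]$, then
\[
T<\frac1\omega\Big(\frac\pi2+\arctan\frac{\mu_0}{\omega}\Big)<\frac\pi\omega\le\frac{E^{3/2}}{8\sigma^2V^{1/2}}.
\]
\end{thm}

Now let $\Omega$ be simply connected, with its upper pole at the origin. Fix $\lambda>0$ so small that $\Gamma\cap\{|x|<4\lambda\}$ is a graph of small slope and the compact sets
\[
K=\{|x+2\lambda e_z|\le\lambda\},\qquad\CC=\{r\le\lambda/4,\ -2\lambda/3\le z\le-\lambda/3\}
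\]
lie in $\Omega$. Put $\Omega_*=\Omega\setminus K$. For $0<\delta<\lambda/16$, form $\Omega_\delta$ by drilling the channel $\{r\le\delta,\ -2\lambda\le z\le\lambda\}$ out of $\Omega_*$ and rounding off the two circular edges symmetrically. We do this so that
\begin{equation}\label{pore}
\Omega_\delta\subset\Omega_*,\qquad\Omega_*\setminus\Omega_\delta\subset\{r\le2\delta,\ -2\lambda\le z\le\lambda\},\qquad|\p\Omega_\delta|\le|\p\Omega_*|+C\delta,
\end{equation}
with $C$ independent of $\delta$. Thus $\Omega_\delta$ is $\Omega$ with a flask-shaped pore. It is smooth and diffeomorphic to a ball, and its closure meets the axis only in $\{z\le-3\lambda\}$.

\begin{thm}[Simply connected drops]\label{ballthm}
Let $(\Omega,v_0,b_0)$ be admissible, let $\Omega$ be simply connected, and let $\lambda$ be as above. There are $M,\delta_0>0$ such that the following holds for $0<\delta<\delta_0$. If there is a classical solution or a Lipschitz solution on $[0,T]$ with data $(\Omega_\delta,v_0|_{\Omega_\delta},b_0|_{\Omega_\delta})$, then
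\[
T<M\delta^{3/2}|\log\delta|^{1/2}.
\]
\end{thm}
Choosing first $\lambda$ and then $\delta$, we obtain the density statement. For every $\epsilon>0$ one can remove from $\Omega$ a set of diameter less than $\epsilon$, changing the volume and the energy by less than $\epsilon$, so that the resulting smooth simply connected drop has life span less than $\epsilon$. This applies in particular to the round ball with $v_0=b_0=0$, which minimizes the energy at fixed volume.

After a collision, a real liquid merges instead of passing through itself. The next theorem allows arbitrary merging and splitting, and shows that a ring must still reach its axis.

\begin{thm}[The hole closes]\label{eulthm}
Let $\Omega(t)$, $0<t<T$, be a measurable family of rotationally symmetric sets of finite perimeter and volume $V>0$, with reduced boundaries $\p^*\Omega(t)$. Let $u,B\in L^\infty(0,T;L^2(\R^3))$ vanish outside $\Omega(t)$, with $u\cdot e_\theta=0$ and $B\times e_\theta=0$. Suppose that the energy \eqref{energy} is at most $E$ for almost every $t$, and that
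\begin{equation}\label{eulmom}
\frac d{dt}\int u\cdot\xi\,dx=\int\nabla\xi:(u\otimes u-B\otimes B)\,dx+\sigma\int_{\p^*\Omega(t)}\nabla\xi:(n\otimes n)\,dS
\end{equation}
in $\mathcal D'(0,T)$ for all divergence-free $\xi\in C_c^\infty(\R^3)$. If for some $\epsilon>0$ we have $\Omega(t)\subset\{r\ge\epsilon\}$ for almost every $t$, then $T<E^{3/2}/(8\sigma^2V^{1/2})$.
\end{thm}

\begin{rmk}[Scope]
Classical solutions exist for a short time by \cite[Theorem 2.1]{LX} for the data of Theorem~\ref{ballthm}, and by \cite{CS07} for rings with $b_0=0$. Our theorems are nonexistence statements, and their proofs use no local theory. We do not determine whether the embedded solution first loses regularity or first touches itself. We prove that, even if it touches itself first, no continuation with a regular flow map reaches the stated time. We give no blow-up profile, and we do not develop a local theory for overlapping domains.
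\end{rmk}

\begin{rmk}[The bounds and the hypotheses]
For a round torus at rest with radii $a<R_0$ and no field, Theorem~\ref{ringthm} gives $T<3.5\,R_0\sqrt{a/\sigma}$. The formal thin-ring approximation predicts collapse at time $\frac43R_0\sqrt{a/\sigma}$. Likewise, $\delta^{3/2}|\log\delta|^{1/2}$ is the order of the formal capillary collapse time of a cylindrical hole of radius $\delta$. Swirl cannot be allowed in Theorem~\ref{ringthm}, because rigidly rotating toroidal drops exist \cite{Gul}.
\end{rmk}

\subsection{Strategy and organisation of the paper}

\noindent\textbf{A virial identity with a sign}

Away from the axis, the field $e_r/r=\nabla\log r$ is divergence free and
\begin{equation}\label{hess}
\nabla\Big(\frac{e_r}r\Big)=\frac{e_\theta\otimes e_\theta-e_r\otimes e_r}{r^2}.
\end{equation}
The velocity and the normal lie in the meridian plane, while the magnetic field is orthogonal to it and enters \eqref{mom} with the opposite sign. So inertia, magnetic tension and surface tension all contribute to \eqref{mom} with the same sign. On a ring this gives a Riccati inequality (Section~\ref{secring}).

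The multiplier $e_r/r$ is known in the theory of axisymmetric Euler flows in $\R^3$, where it gives a priori estimates \cite{CI} and Liouville theorems \cite{JX}. Integral proofs of breakdown go back at least to Glassey \cite{Gla} and Sideris \cite{Sid}; for interfaces see \cite{Cou}.
\bigskip

\noindent\textbf{Separating the neck from the axis}

A simply connected drop contains a segment of the axis, and there the multiplier produces a pressure term with no sign. Cutting it off outside a fixed neighbourhood of the neck does not help, because the energy cannot prevent a thin jet along the axis from entering that neighbourhood.

We use the topology of the pore instead. A relative energy estimate shows that a small solid torus of vacuum inside the pore stays empty (Section~\ref{secrel}). The angle of a particle around this torus is then a continuous real-valued function. The axis particles always have angle below $-\pi/2$, while the neck starts with angle above $\pi/2$. We cut off the multiplier in this angle (Section~\ref{secsheet}). The cut-off takes place far from the axis, so its cost is bounded by the energy. Section~\ref{secclose} closes the argument.

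\paragraph*{List of symbols:}
\begin{itemize}
\item $R,Z$: the cylindrical coordinates of $\eta(t,y)$.
\item $\|\cdot\|_0$: the $L^2$ norm on the reference domain; $\|\cdot\|_{s,\Gamma}$: the $H^s(\Gamma)$ norm.
\item $A(t)$: the area of the boundary, counted with multiplicity.
\item $\Theta$, $\Sigma(t)$: the angle around the vacuum torus and the set $\{\Theta>\pi/4\}$.
\item $C,c$: positive constants whose dependence is stated in each section.
\end{itemize}

\section{Preliminary Lemmas}
In this section $\eta$ is a Lipschitz map satisfying (i) and (ii) of Definition~\ref{weakdef}. We parametrize the generating curve of $\Gamma$ by $s$, with the fluid on the left in the $(r,z)$-plane.

\begin{lem}\label{merid}
Let $L$ be a Lipschitz constant of $\eta$. Then $R\ge L^{-2}r$, and $R=0$ where $r=0$. Moreover
\[
v=\p_tR\,e_r+\p_tZ\,e_z,\qquad b=\beta R\,e_\theta,\qquad n\,dS=R\,(\p_sZ\,e_r-\p_sR\,e_z)\,ds\,d\theta.
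\]
\end{lem}
\begin{proof}
Continuity of $\eta$ forces $R=0$ on the axis. Almost everywhere we have
\[
1=\det\p\eta=\frac Rr\,(\p_rR\,\p_zZ-\p_zR\,\p_rZ),
\]
and the bracket is at most $L^2$ in absolute value. Hence $|R|\ge L^{-2}r$ everywhere, by continuity. Since $R=r$ at $t=0$, the sign is positive. The three formulas follow by differentiating (ii), using $b_0\cdot\p=\beta\p_\theta$.
\end{proof}

The second lemma collects two standard facts about Lipschitz maps.
\begin{lem}\label{divlem}
For every $t$ and every local field $W$,
\begin{equation}\label{div}
\int_\Omega\dive W\,dy=\int_\Gamma W\cdot n\,dS.
\end{equation}
If $O\subset\R^3$ is open and disjoint from $\overline\Omega$, and $\eta([0,T']\times\Gamma)$ does not meet $O$, then $\eta([0,T']\times\overline\Omega)$ does not meet $O$.
\end{lem}
\begin{proof}
Let $N$ and $dS_0$ be the normal and the area element of $\Gamma$ itself. For arbitrary smooth $\eta$ and $W$, Piola's identity gives
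\[
\int_\Omega\cof(\p\eta):\p W\,dy=\int_\Gamma W\cdot\cof(\p\eta)N\,dS_0,
\]
and $\cof(\p\eta)N\,dS_0=n\,dS$ involves only tangential derivatives. The identity extends to Lipschitz maps by mollification, since minors of gradients are weakly-$*$ continuous, both in $\Omega$ and on $\Gamma$. Inserting $\p W=(\nabla W)\p\eta$ and $\det\p\eta=1$ gives \eqref{div}.

For the second claim let $t\le T'$. By homotopy invariance, $\deg(\eta(t,\cdot),\Omega,x)=0$ for $x\in O$. The change of variables formula for Lipschitz maps \cite[Chapter 5]{FG} gives
\[
\int_\Omega\mathbf 1_O(\eta(t,y))\,dy=\int_O\deg(\eta(t,\cdot),\Omega,x)\,dx=0.
\]
The preimage of $O$ is relatively open in $\overline\Omega$ and has measure zero, so it is empty.
\end{proof}

The last lemma bounds the capillary term of the virial identity from below.
\begin{lem}\label{geo}
If $\Omega$ is a ring of volume $V$, then for every $t$
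\begin{equation}\label{geoineq}
V\le\frac{A}{8\pi}\int_\Gamma\frac{|n^r|}R\,dS,\qquad\text{and hence}\qquad\int_\Gamma\frac{(n^r)^2}{R^2}\,dS\ge\frac{64\pi^2V^2}{A^3}.
\end{equation}
The same inequalities, with $r$ in place of $R$, hold for any rotationally symmetric set of finite volume $V$ and finite perimeter $A$ contained in some $\{r\ge\epsilon\}$, $\epsilon>0$.
\end{lem}
\begin{proof}
Applying \eqref{div} to $W=\frac12Re_r$ gives $V=\pi\oint R^2\,\p_sZ\,ds$. The total variation of $R^2$ along the closed curve is $\oint2R|\p_sR|\,ds\le A/\pi$, so its oscillation is at most $A/(2\pi)$. Thus $|R^2-m|\le A/(4\pi)$ for some constant $m$. Since $\oint\p_sZ\,ds=0$,
\[
V=\pi\oint(R^2-m)\,\p_sZ\,ds\le\frac A4\oint|\p_sZ|\,ds=\frac A{8\pi}\int_\Gamma\frac{|n^r|}R\,dS.
\]
The second inequality follows from the Cauchy--Schwarz inequality.

For a set of finite perimeter, consider its meridian section in the variables $(r^2/2,z)$, where it has area $V/(2\pi)$. Let $L_1$ and $L_2$ be the measures of its essential projections onto the first and second coordinate axes. Then $V\le2\pi L_1L_2$. Almost every slice of positive length has at least two boundary points. Slicing \cite[Section 3.11]{AFP} therefore gives
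\[
2L_1\le\frac1{2\pi}\int|n\cdot e_z|\,dS\le\frac A{2\pi},\qquad2L_2\le\frac1{2\pi}\int\frac{|n^r|}r\,dS,
\]
and the first inequality of \eqref{geoineq} follows again.
\end{proof}

\section{Propagation of the Symmetry}\label{secsym}
This section reduces Theorems~\ref{ringthm} and \ref{ballthm} to Lipschitz solutions. The published uniqueness theorems concern embedded domains, so we argue directly. Constants in this section may depend on the solution.

\begin{prop}\label{sym}
Every classical solution with admissible data is a Lipschitz solution.
\end{prop}

Property (i) is part of \eqref{MHDL}. Since $\dive b_0=0$ and $b_0$ is tangent to $\Gamma$, the operator $b_0\cdot\p$ is antisymmetric in $L^2(\Omega)$. Multiplying \eqref{MHDL} by $v$ and using $A'=\int_\Gamma\HH\,v\cdot n\,dS$ gives (iii) with equality. A divergence-free local field satisfies $\p_tW=(\nabla W)v$ and $\bp W=(\nabla W)b$, and also
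\[
-\int_\Omega W\cdot\nabla Q\,dy=-\sigma\int_\Gamma\HH\,W\cdot n\,dS=-\sigma\int_\Gamma\big(\dive W-\nabla W:(n\otimes n)\big)\,dS.
\]
This gives (iv). It remains to prove (ii).

\subsection{Rotational symmetry: A linearized energy estimate}
Let $Jy=e_z\times y$. For each $\alpha\in\R$, the pair $\big(e^{-\alpha J}\eta(t,e^{\alpha J}y),\,Q(t,e^{\alpha J}y)\big)$ solves \eqref{MHDL} with the same data. Its derivative at $\alpha=0$ is
\[
w=(Jy\cdot\p)\eta-J\eta,\qquad q=(Jy\cdot\p)Q,
\]
and $w=\p_tw=0$ at $t=0$. Put $\Pi=q-w\cdot\nabla Q$, and $\phi=w\cdot n$ on $\Gamma$. The variation of $\nabla_iQ$ is $\nabla_iq-\nabla_iw_j\nabla_jQ$. The variation of $\HH$ is $-\Delta_g\phi-|\mathrm{II}|^2\phi+w^\top\cdot\nabla_g\HH$. Here $g$ is the induced metric, $\mathrm{II}$ is the second fundamental form, and $\top$ denotes the tangential part. Differentiating \eqref{MHDL} in $\alpha$, we obtain
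\begin{equation}\label{lin}
\begin{cases}
\p_t^2w-\bp^2w+\nabla\Pi+(\nabla^2Q)w=0,\quad\dive w=0&\text{in }\Omega,\\
\Pi=-\sigma\Delta_g\phi+k\phi&\text{on }\Gamma,
\end{cases}
\end{equation}
where $k=-\sigma|\mathrm{II}|^2-n\cdot\nabla Q$.

Set $\tw=\p_tw-(\nabla v)w$. From $[\p_t,\nabla_i]=-\nabla_iv_j\nabla_j$, $\dive v=0$ and $\p_tn=-((\nabla v)^Tn)^\top$ we find
\[
\dive\tw=0,\qquad\tw\cdot n=\p_t\phi-\big(n\cdot(\nabla v)n\big)\phi.
\]
In addition, pointwise,
\begin{align*}
\p_t\tw-\bp^2w+\nabla\Pi&=O(|w|+|\tw|),\\
\bp\tw-\p_t\bp w&=O(|w|+|\bp w|).
\end{align*}
We multiply the first relation by $\tw$ and integrate by parts. The pressure contributes
\[
\int_\Gamma\Pi\,\tw\cdot n\,dS=\frac12\frac d{dt}\int_\Gamma\big(\sigma|\nabla_g\phi|^2+k\phi^2\big)\,dS+O(\|\phi\|_{1,\Gamma}^2).
\]
Hence, for any constant $\Lambda>0$, the quantity
\[
\mathcal N=\|\tw\|_0^2+\|\bp w\|_0^2+\int_\Gamma\big(\sigma|\nabla_g\phi|^2+k\phi^2\big)\,dS+\Lambda\|w\|_0^2
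\]
satisfies
\begin{equation}\label{linen}
\mathcal N'\le C\big(\|\tw\|_0^2+\|\bp w\|_0^2+\|\phi\|_{1,\Gamma}^2+\|w\|_0^2\big).
\end{equation}
Extend $\phi$ to $\overline\phi\in H^1(\Omega)$ with norm at most $C\|\phi\|_{1,\Gamma}$. Since $\dive w=0$,
\[
\int_\Gamma\phi^2\,dS=\int_\Omega w\cdot\nabla\overline\phi\,dy\le C\|w\|_0\|\phi\|_{1,\Gamma}.
\]
So for large $\Lambda$ the bracket in \eqref{linen} is at most $C\mathcal N$. As $\mathcal N(0)=0$, Gronwall's inequality gives $w=0$. Then \eqref{lin} gives $\Pi=0$, and so $q=0$. In other words,
\begin{equation}\label{equiv}
(Jy\cdot\p)\eta=J\eta,\qquad(Jy\cdot\p)Q=0.
\end{equation}

\subsection{Absence of swirl}
Since $b_0=\beta Jy$ and $Jy\cdot\p\beta=0$, \eqref{equiv} gives $\bp^2\eta=\beta^2J^2\eta$. It also gives $J\eta\cdot\nabla Q=(Jy\cdot\p)Q=0$. Therefore
\[
\p_t(v\cdot J\eta)=v\cdot Jv+\beta^2J^2\eta\cdot J\eta-J\eta\cdot\nabla Q=0,
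\]
and $v\cdot J\eta=0$ for all time. If $y$ is off the axis, then $J\eta=(\p\eta)Jy\ne0$. So $\eta(t,y)$ stays off the axis and its polar angle is constant in $t$. Together with \eqref{equiv}, this proves (ii) and Proposition~\ref{sym}.\qed

\section{Virial Estimates for Rings}\label{secring}
Theorems~\ref{ringthm} and \ref{eulthm} both come from the following differential inequality.

\begin{prop}\label{ric}
Let $\eta$ be a Lipschitz solution on $[0,T]$, and let $\Omega$ be a ring. Then $\mu(t)=\frac1V\int_\Omega v^r/R\,dy$ has a Lipschitz representative with $\mu(0)=\mu_0$, and
\begin{equation}\label{riccati}
\mu'\le-\mu^2-\omega^2\qquad\text{almost everywhere in }[0,T].
\end{equation}
\end{prop}
Equivalently, the geometric mean $\varrho=\exp\big(\frac1V\int_\Omega\log R\,dy\big)$ of the distance to the axis satisfies $\varrho''\le-\omega^2\varrho$.

\subsection{Proof of Proposition \ref{ric} and Theorem \ref{ringthm}}
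By Lemma~\ref{merid}, $R$ has a positive lower bound. So $W=e_r/R$ is a divergence-free local field. We insert it into \eqref{mom} and use \eqref{hess}, together with $v\cdot e_\theta=n\cdot e_\theta=0$ and $b=\beta Re_\theta$. This gives
\begin{equation}\label{virial}
V\mu'=-\int_\Omega\Big(\frac{v^r}R\Big)^2dy-\int_\Omega\beta^2\,dy-\sigma\int_\Gamma\frac{(n^r)^2}{R^2}\,dS.
\end{equation}
The first integral is at least $V\mu^2$. The second equals $\int_\Omega|b_0|^2/r^2\,dy$. By Lemma~\ref{geo} and $A\le E/\sigma$, the third is at least $64\pi^2\sigma^3V^2/E^3$. This proves \eqref{riccati}.

By \eqref{riccati}, the Lipschitz function $\arctan(\mu/\omega)$ has derivative at most $-\omega$. It is larger than $-\pi/2$ at time $T$, so
\[
\omega T<\frac\pi2+\arctan\frac{\mu_0}\omega.
\]
Together with Proposition~\ref{sym}, this proves Theorem~\ref{ringthm}.\qed

\subsection{Proof of Theorem \ref{eulthm}}
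For a function $\psi(r,z)$, the field
\begin{equation}\label{stream}
\xi[\psi]=\frac1r\big(\p_z\psi\,e_r-\p_r\psi\,e_z\big)
\end{equation}
is divergence free, and $\xi[z]=e_r/r$. Take $\psi_j=z\,\chi_1(r)\chi_2(|x|/j)$. Here $\chi_1$ and $\chi_2$ are smooth, $\chi_1$ vanishes near $0$ and equals $1$ for $r\ge\epsilon/2$, and $\chi_2$ has compact support and equals $1$ near $0$. On $\{r\ge\epsilon\}$ the fields $\xi[\psi_j]$ and their gradients are bounded uniformly in $j$, and they converge pointwise to $e_r/r$ and its gradient. By dominated convergence, \eqref{eulmom} holds for $\xi=e_r/r$.

Thus $\mu=\frac1V\int u^r/r\,dx$ has a Lipschitz representative. It satisfies \eqref{virial} with $u$, $r$ and $|B|^2/r^2$ in place of $v$, $R$ and $\beta^2$, the integrals being taken over $\Omega(t)$ and $\p^*\Omega(t)$. The second part of Lemma~\ref{geo} gives $\mu'\le-\mu^2-\omega_0^2$, where $\omega_0^2=64\pi^2\sigma^4V/E^3$. As before, $T<\pi/\omega_0$.\qed

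\section{Relative Energy Estimates}\label{secrel}
In the remaining sections $\eta$ is a Lipschitz solution on $[0,T]$ with the data of Theorem~\ref{ballthm}. We now write $\Gamma=\p\Omega_\delta$, and integrals in $dy$ are over $\Omega_\delta$ unless indicated otherwise. The constants $C,c$ depend only on $\Omega,v_0,b_0,\sigma,\lambda$ and the constant in \eqref{pore}. \emph{They do not depend on $\delta$ or on the solution.} We take $\delta$ small in terms of these constants and put $T_1=\min\{T,\delta\}$. By (iii) and \eqref{pore},
\begin{equation}\label{basic}
\|v\|_0+\|b\|_0+A(t)\le C\qquad\text{for almost every }t.
\end{equation}

Since $\p\Omega$ is connected, $v_0$ is the curl of a field in $C^\infty(\overline\Omega)$. Extending this potential and averaging over rotations, we obtain an axisymmetric divergence-free field $U\in C_c^\infty(\R^3)$ with $U=v_0$ in $\Omega$. By its symmetry, $U^r/r$ is smooth on $\R^3$. Define
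\[
\tv=v-U(\eta),\qquad x_*=(\lambda/2,-2\lambda),\qquad\TT_d=\{x:|(r,z)-x_*|<d\}.
\]
The closure of the solid torus $\TT_{\lambda/4}$ lies in the interior of the cavity $K$.

\begin{prop}\label{rel}
For almost every $t\le T_1$,
\begin{equation}\label{relest}
\|\tv\|_0^2+\int_\Gamma\mathbf 1_{\CC\cup\TT_{\lambda/4}}(\eta)\,dS\le C\delta.
\end{equation}
Moreover, $\eta(t,y)\notin\TT_{\lambda/8}$ for all $(t,y)\in[0,T_1]\times\overline{\Omega_\delta}$.
\end{prop}

\subsection{Comparison with the closed cavity}
We use a relative energy of the kind employed in weak--strong uniqueness proofs for interface problems \cite{FH}. Fix $X\in C_c^\infty(\R^3;\R^3)$ with $|X|\le1$, equal to the outward unit normal of $\Omega_*$ on $\p\Omega_*$, and vanishing on $\CC\cup\TT_{\lambda/4}$. This is possible because that set has positive distance from $\p\Omega_*$.

For $h\in C_c^\infty(\R^3)$, \eqref{basic} gives
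\begin{equation}\label{slow}
\Big|\int h(\eta(t,y))\,dy-\int h(y)\,dy\Big|\le C\|\nabla h\|_{L^\infty}\,t.
\end{equation}
By \eqref{mom} with $W=U(\eta)$ and \eqref{basic}, we have $\int v\cdot U(\eta)\,dy\ge\|v_0\|_0^2-Ct$. By \eqref{slow}, $\|U(\eta)\|_0^2\le\|v_0\|_0^2+Ct$. Hence
\begin{equation}\label{kin}
\tfrac12\|\tv\|_0^2\le\tfrac12\|v\|_0^2-\tfrac12\|v_0\|_0^2+Ct.
\end{equation}
Next, $|b|=|\beta|R$ and $\|R(t)-r\|_0\le Ct$, so
\begin{equation}\label{mag}
\tfrac12\|b_0\|_0^2\le\tfrac12\|b\|_0^2+Ct.
\end{equation}
Finally, $\int_{\Omega_*}\dive X\,dx=|\p\Omega_*|$ and $|\Omega_*\setminus\Omega_\delta|\le C\delta^2$. By \eqref{div}, \eqref{slow} and \eqref{pore},
\begin{equation}\label{area}
\int_\Gamma X(\eta)\cdot n\,dS=\int(\dive X)(\eta)\,dy\ge|\p\Omega_*|-C\delta^2-Ct\ge A(0)-C(\delta+t).
\end{equation}
Combining \eqref{kin}--\eqref{area} with the energy inequality (iii), we get
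\[
\frac12\|\tv\|_0^2+\sigma\int_\Gamma\big(1-X(\eta)\cdot n\big)\,dS\le C(\delta+t).
\]
The boundary integrand is nonnegative, and it equals $1$ where $\eta\in\CC\cup\TT_{\lambda/4}$. Since $t\le\delta$, this proves \eqref{relest}.

\subsection{The vacuum torus stays empty}
Suppose that $\eta(t,\Gamma)$ meets the open set $\TT_{\lambda/8}$ for some $t\le T_1$. By continuity this also happens at a time at which \eqref{relest} holds. At that time the curve $s\mapsto(R,Z)$, which is connected and has its ends on the axis, crosses the annulus $\lambda/8\le|(r,z)-x_*|<\lambda/4$. In this annulus $r\ge\lambda/4$. So the boundary has area at least $2\pi\cdot\frac\lambda4\cdot\frac\lambda8$ inside $\TT_{\lambda/4}$, which contradicts \eqref{relest} for small $\delta$.

Thus $\eta([0,T_1]\times\Gamma)$ does not meet $\TT_{\lambda/8}$. The second part of Lemma~\ref{divlem} completes the proof of Proposition~\ref{rel}.\qed

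\section{Virial Estimates on the Upper Sheets}\label{secsheet}
By Proposition~\ref{rel}, the plane vector $(R,Z)-x_*$ has length at least $\lambda/8$ on $[0,T_1]\times\overline{\Omega_\delta}$. At $t=0$ it never points in the direction $(-1,0)$, because the segment $\{0\le r\le\lambda/2,\ z=-2\lambda\}$ lies in the interior of $K$. Its argument in $(-\pi,\pi)$ is therefore continuous at $t=0$. By homotopy lifting, this argument extends to a continuous function
\[
\Theta:[0,T_1]\times\overline{\Omega_\delta}\to\R,\qquad(R,Z)-x_*=|(R,Z)-x_*|\,(\cos\Theta,\sin\Theta).
\]
Let $y$ be a particle on the axis. Initially $z\le-3\lambda$, so $\Theta(0,y)\in(-\pi,-\pi/2)$. At all times $R(t,y)=0$, so $\cos\Theta(t,y)<0$. By continuity,
\begin{equation}\label{axis}
\Theta(t,y)<-\pi/2\qquad\text{for all }t\le T_1\text{ and all }y\in\overline{\Omega_\delta}\text{ on the axis.}
\end{equation}
Hence the set $\Sigma(t)=\{y:\Theta(t,y)>\pi/4\}$ contains no axis particle, however far the axis particles travel. Define
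\[
D(t)^2=\int_{\Sigma(t)}\Big(\frac{\tv^r}R\Big)^2dy,\qquad S(t)=\int_{\Gamma\cap\Sigma(t)}\frac{(n^r)^2}{R^2}\,dS.
\]

\begin{prop}\label{sheet}
There are a constant $c_0>0$, independent of $\delta$ and of the solution, and a Lipschitz function $G$ on $[0,T_1]$ with $G(0)=0$, such that for almost every $t$
\begin{align}
G'&\ge\frac12D^2+\frac{c_0}\delta,\label{Glow}\\
G&\le C\sqrt\delta+\int_{\Sigma(t)}\frac{|\tv^r|}R\,dy.\label{Gup}
\end{align}
\end{prop}

\subsection{The multiplier}
Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=0$ on $(-\infty,-\pi/4]$ and $\zeta=1$ on $[\pi/4,\infty)$. Let $\vartheta\in\R$ be the polar angle about $x_*$ on the universal cover of $\R^2\setminus\{x_*\}$. On this cover consider
\[
\psi=(z+2\lambda)\,\zeta(\vartheta),
\]
and the field $\xi=\xi[\psi]$ of \eqref{stream}. It vanishes for $\vartheta\le-\pi/4$ and equals $e_r/r$ for $\vartheta\ge\pi/4$. In the sector $|\vartheta|\le\pi/4$ we have $r\ge\lambda/2$, and $\psi$ is homogeneous of degree one in $(r,z)-x_*$. Therefore
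\begin{equation}\label{sector}
|\xi|+|\nabla\xi|\le C\qquad\text{for }|\vartheta|\le\pi/4,\quad|(r,z)-x_*|\ge\lambda/8.
\end{equation}

Let $W(t,y)$ be the value of $\xi$ at $\eta(t,y)$ on the branch $\vartheta=\Theta(t,y)$. Near an axis particle $W=0$, by \eqref{axis}. Near any other particle $R>0$, by Lemma~\ref{merid}, and $\Theta$ is a smooth branch of the angle composed with $\eta$. So $W$ is a divergence-free local field on $[0,T_1]\times\overline{\Omega_\delta}$.

We insert $W$ into \eqref{mom}. On $\Sigma(t)$ we use \eqref{hess}, as in \eqref{virial}. On $\{|\Theta|\le\pi/4\}$ we use \eqref{sector} and \eqref{basic}. This gives
\begin{equation}\label{locvir}
-\frac d{dt}\int v\cdot W\,dy\ge\int_{\Sigma(t)}\Big(\Big(\frac{v^r}R\Big)^2+\beta^2\Big)dy+\sigma S(t)-C.
\end{equation}
The function $U\cdot\xi$ equals $U^r/r$ for $\vartheta\ge\pi/4$ and vanishes for $\vartheta\le-\pi/4$. By \eqref{sector}, its gradient is bounded by $C$ at every point visited by the fluid. Hence $\big|\frac d{dt}\int U(\eta)\cdot W\,dy\big|\le C$.

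Let $G$ be the Lipschitz representative of $-\int\tv\cdot W\,dy$. Then $G(0)=0$, because $U=v_0$ in $\Omega_\delta$. Since $|U^r(\eta)|\le CR$, we have $(v^r/R)^2\ge\frac12(\tv^r/R)^2-C$. So \eqref{locvir} yields
\begin{equation}\label{Gprime}
G'\ge\tfrac12D^2+\sigma S-C.
\end{equation}
Outside $\Sigma(t)$ we have $|W|\le C$, so \eqref{Gup} follows from \eqref{relest}.

\subsection{The capillary force in the neck}
It remains to bound $S$ from below. Let $f=f_1(r)f_2(z)$, with $f_1,f_2$ smooth and $[0,1]$-valued. We take $f_1=1$ on $[0,\lambda/8]$ and $f_1=0$ on $[\lambda/4,\infty)$, and $f_2\not\equiv0$ supported in $(-2\lambda/3,-\lambda/3)$. Then $f$ is supported in $\CC$, and $h=-r^{-1}\p_rf$ belongs to $C_c^\infty(\R^3)$.

Where $\Theta=\pi/4$ we have $R>\lambda/2$, so $f(\eta)$ and $h(\eta)$ vanish nearby. Together with \eqref{axis}, this shows that $Y=\mathbf 1_{\Sigma(t)}f(\eta)\,e_r/R$ is a local field, with $\dive Y=-\mathbf 1_{\Sigma(t)}h(\eta)$. By \eqref{div},
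\[
I(t):=\int_{\Sigma(t)}h(\eta)\,dy=-\int_{\Gamma\cap\Sigma(t)}f(\eta)\,\frac{n^r}R\,dS.
\]
For the same reason $\mathbf 1_{\Sigma(t)}h(\eta)$ is Lipschitz, with time derivative bounded by $C|v|$. So $|I(t)-I(0)|\le Ct$.

The support of $h$ lies in $\CC\cap\{r\ge\lambda/8\}$. By \eqref{pore} this set is contained in $\Omega_\delta$, and $\Theta(0,\cdot)\in(\pi/2,\pi)$ on it. Therefore
\[
I(0)=\int_{\R^3}h\,dx=2\pi\int_\R f_2\,dz>0,
\]
which does not depend on $\delta$. For small $\delta$ we conclude that $I(t)\ge I(0)/2$ on $[0,T_1]$. The Cauchy--Schwarz inequality and \eqref{relest} now give
\[
\frac{I(0)^2}4\le S(t)\int_\Gamma\mathbf 1_\CC(\eta)\,dS\le C\delta\,S(t).
\]
Thus $S\ge c/\delta$. For small $\delta$, \eqref{Gprime} implies \eqref{Glow}, and Proposition~\ref{sheet} is proved.\qed

\section{Closing the estimates}\label{secclose}
We now prove Theorem~\ref{ballthm}. By Proposition~\ref{sym} it suffices to treat Lipschitz solutions. Put
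\[
\ell=|\log\delta|,\qquad\tau=\delta^{3/2}\ell^{1/2}.
\]
Let $M\ge1$ be a constant to be chosen, and take $\delta$ so small that $\ell\ge1$ and $M\tau\le\delta$. Suppose, for a contradiction, that $T\ge M\tau$. Then $[0,M\tau]\subset[0,T_1]$. None of the constants $C,C_1,c_0$ below depends on $M$.

\subsection{Control of $G$ by $D$}
Put $\rho=\sqrt M\,\delta$ and $\Phi(t)=\|(R+\rho)^{-1}\|_0$. Since $\rho\ge\delta$,
\[
\Phi(0)^2\le\int_\Omega\frac{dy}{(r+\delta)^2}\le C\ell.
\]
From $|\p_tR|=|v^r|\le CR+|\tv|$ we get
\[
\big|\p_t(R+\rho)^{-1}\big|\le C(R+\rho)^{-1}+\rho^{-2}|\tv|.
\]
Minkowski's and Gronwall's inequalities and \eqref{relest} then give, for $t\le M\tau$,
\[
\Phi(t)\le C\big(\sqrt\ell+\rho^{-2}M\tau\sqrt\delta\,\big)=2C\sqrt\ell.
\]
Using $\frac1R=\frac1{R+\rho}+\frac\rho{R(R+\rho)}$, we find
\[
\int_{\Sigma(t)}\frac{|\tv^r|}R\,dy\le\Phi(t)\big(\|\tv\|_0+\rho D(t)\big).
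\]
So \eqref{Gup} and \eqref{relest} provide a constant $C_1$ such that
\begin{equation}\label{GD}
G\le C_1\sqrt{\delta\ell}+C_1\sqrt{M\ell}\;\delta\,D\qquad\text{almost everywhere in }[0,M\tau].
\end{equation}

\subsection{Riccati argument}
Choose $M>\max\{1,\ 4C_1/c_0,\ 32C_1^2/c_0\}$. By \eqref{Glow} we have $G(t)\ge c_0t/\delta$. On $[M\tau/2,M\tau]$ this gives
\[
G\ge\frac{c_0M}2\sqrt{\delta\ell}\ge2C_1\sqrt{\delta\ell}.
\]
On this interval the first term on the right of \eqref{GD} can therefore be absorbed, and $G\le2C_1\sqrt{M\ell}\,\delta D$. Inserting this into \eqref{Glow}, we obtain
\[
G'\ge\frac{G^2}{8C_1^2M\ell\delta^2}.
\]
We divide by $G^2$ and integrate over $[M\tau/2,M\tau]$:
\[
\frac1{16C_1^2\sqrt{\delta\ell}}=\frac{M\tau/2}{8C_1^2M\ell\delta^2}\le\frac1{G(M\tau/2)}\le\frac2{c_0M\sqrt{\delta\ell}}.
\]
This says that $M\le32C_1^2/c_0$, contrary to the choice of $M$. Hence $T<M\tau$, and Theorem~\ref{ballthm} is proved.\qed

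\end{document}
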